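\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Bn}{B^\circ}
\newcommand{\PF}{\mathbf P}
\newcommand{\Pn}{\mathbf P^\circ}
\newcommand{\HF}{\mathbf H}
\newcommand{\QF}{\mathbf Q}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Lc}{\mathcal L}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\meas}{meas}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Sharp Quasi-Classical Estimates]{On Sharp Eigenvalue Estimates for the Perturbed Landau Hamiltonian and a Quasi-Classical Trace Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

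\begin{abstract}
A decaying potential splits each Landau level into a cluster of eigenvalues. We prove that the quasi-classical expression which describes the clusters asymptotically is an upper bound for their Riesz means of order $\gamma\ge3$, and that $3$ is the smallest such order. The proof rests on an extension of the Golden--Thompson inequality to all functions with non-negative fourth derivative. This extension gives the Lieb--Thirring inequality with the quasi-classical constant for $\gamma\ge3$ and an arbitrary kinetic energy. Its multiplicative version improves Lieb's constant in the Cwikel--Lieb--Rozenblum estimate.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with non-asymptotic estimates for the eigenvalues of the Schr\"odinger and Pauli operators with a constant magnetic field and a perturbation vanishing at infinity. Its starting point is the work of Rozenblum and Tashchiyan \cite{RT2} on the asymptotics of these eigenvalues.

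In a constant field $\Bn>0$ in the plane, the spectrum of the lower component $\Pn$ of the Pauli operator is the set of Landau levels $\Lambda_q=2q\Bn$, $q\ge0$. Each level holds $\Bn/2\pi$ states per unit area, and a decaying perturbation turns it into a cluster of eigenvalues $\lambda_{q,k}$. For a sufficiently regular electric potential $V$ with power-like decay, Raikov \cite{Ra} proved the quasi-classical formula
\begin{equation}\label{1:asymp}
\#\{k:\pm(\lambda_{q,k}-\Lambda_q)>s\}\sim\frac{\Bn}{2\pi}\meas\{x:\pm V(x)>s\},\qquad s\to+0 .
\end{equation}
If the field is replaced by $\Bn+b$, the formula holds with $V+2qb$ in place of $V$, see \cite{RT2} and also \cite{Iv}. For compactly supported perturbations the clusters can still be infinite \cite{RW,RT1}, so no multiple of the right-hand side of \eqref{1:asymp} bounds the left-hand side in general.

One would like to know what remains of \eqref{1:asymp} for a fixed $s$ and a potential with no regularity. For $-\Delta+V$ the answer is given in terms of Riesz means: the sum of the powers $\gamma\ge3/2$ of the moduli of the negative eigenvalues never exceeds its quasi-classical value. This is due to Lieb and Thirring \cite{LT} and Aizenman and Lieb \cite{AL} in dimension one, and to Laptev and Weidl \cite{LW} in all dimensions. The proofs depend on trace formulas special to $-d^2/dx^2$. The theorem in \cite{LW} admits a magnetic field, but its right-hand side does not see the Landau levels.

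Estimates that do see them were found by Lieb, Solovej and Yngvason \cite{LSY1,LSY2} and by Frank and Olofsson \cite{FO}. They concern the spectrum below the lowest level, and their constants exceed the quasi-classical one. That constant was reached for special potentials, namely for the harmonic oscillator \cite{FO} and for the Dirichlet problem in a domain \cite{ELV,FLW}.

Here we obtain it for general potentials and all Landau levels. Write $r_\pm=\max(\pm r,0)$. If the oscillation of $V$ is less than the distance $2\Bn$ between the levels, so that the clusters are separated, then
\begin{equation}\label{1:cluster}
\sum_k\big(\pm(\lambda_{q,k}-\Lambda_q)-s\big)_+^\gamma\le\frac{\Bn}{2\pi}\int_{\R^2}(\pm V-s)_+^\gamma\,dx
\end{equation}
for all $q\ge0$, $s\ge0$ and $\gamma\ge3$. Without any restriction on the size of $V$ we have
\begin{equation}\label{1:LT}
\Tr(\Pn+V)_-^\gamma\le\frac{\Bn}{2\pi}\sum_{q=0}^\infty\int_{\R^2}(\Lambda_q+V)_-^\gamma\,dx,\qquad\gamma\ge3,
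\end{equation}
and a similar estimate in every gap (Theorem \ref{6:main}). The constant cannot be reduced, and for each $\gamma<3$ both statements are false (Theorem \ref{6:sharp}). In dimension three the corresponding inequality holds if and only if $\gamma\ge5/2$ (Theorem \ref{6:3d}). Perturbations of the magnetic field are treated in Theorem \ref{6:magn}. There the estimate involves the densities of the perturbed spectral subspaces, and we do not claim that it is optimal.

These results come from a general fact about two self-adjoint operators (Theorem \ref{3:add}). For Hermitian matrices $A$, $C$ with spectral projections $P_a$, $Q_c$ it says that
\begin{equation}\label{1:GT}
\Tr f(A+C)\le\sum_{a,c}f(a+c)\Tr P_aQ_c\qquad\text{whenever } f^{(4)}\ge0 .
\end{equation}
The case $f(r)=e^r$ is the Golden--Thompson inequality \cite{Go,Th}. Since no structure of the operators is used, we also get
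\begin{equation}\label{1:general}
\Tr\big(\omega(-i\nabla)+V\big)_-^\gamma\le\frac1{(2\pi)^d}\iint_{\R^{2d}}\big(\omega(\xi)+V(x)\big)_-^\gamma\,d\xi\,dx,\qquad\gamma\ge3,
\end{equation}
for every measurable symbol $\omega\ge0$ (Theorem \ref{4:LT}). This determines the sharp Lieb--Thirring constants, for $\gamma\ge3$, of all fractional and polyharmonic operators $(-\Delta)^l$ in all dimensions. As far as we know, for $l\ne1$ the quasi-classical value had not been established for any finite $\gamma$; see \cite{Fr2} for a survey. A multiplicative version of \eqref{1:GT} gives the Cwikel--Lieb--Rozenblum (CLR) estimate in $\R^3$ with $6.37$ times the quasi-classical constant, in place of Lieb's $6.87$ \cite{Li} (Theorem \ref{4:CLR}).

Some earlier ideas should be pointed out. When one of the operators takes only the values $0$ and $-\infty$, an inequality of the type \eqref{1:GT} is Berezin's \cite{Be}, and convexity of $f$ is enough. The condition $f^{(4)}\ge0$ appears in Hein\"avaara's comparison of free and classical convolutions \cite{He}, which corresponds to \eqref{1:GT} for freely independent operators. Cutting the kinetic energy at a variable level and integrating over the level is the basis of Rumin's method \cite{Ru,Fr1}. We cut both operators at the same level and differentiate the trace along the resulting path; no constant is lost in this way. The passage to dimension three follows \cite{LW}, and the use of the commutation relations in a variable field follows \cite{Iw,RT1,RT2}.

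\section{The operators and some variational facts}

\subsection{The constant field}
Let $B$ be a smooth bounded function on $\R^2$ and $\Delta\Psi=B$. We put $\mathbf A=(-\partial_2\Psi,\partial_1\Psi)$, $\bar\partial=(\partial_1+i\partial_2)/2$, and
\[
\HF=(-i\nabla-\mathbf A)^2,\qquad \QF=-2ie^{-\Psi}\bar\partial e^{\Psi}.
\]
The components of the Pauli operator in $L_2(\R^2)$ are
\begin{equation}\label{2:comm}
\PF_-=\QF^*\QF=\HF-B,\qquad\PF_+=\QF\QF^*=\PF_-+2B .
\end{equation}
For $B=\Bn$ the three operators differ by constants, so we consider only $\PF_-$ and denote it by $\Pn$. Let $P_q$ be its spectral projection for the level $\Lambda_q$. The kernel of $P_q$ equals $\Bn/2\pi$ on the diagonal and has Gaussian decay away from it.

\subsection{The perturbations}
In Sections 5 and 6, a potential on $\R^2$ is a real function $V$ such that $\int_{|y-x|<1}V(y)^2dy$ is bounded in $x$. We call $V$ \emph{decaying} if this integral tends to zero as $|x|\to\infty$. By the diamagnetic inequality \cite{AHS}, a potential has relative bound zero with respect to $\PF_-$, and a decaying one is relatively compact. If $B-\Bn$ tends to zero at infinity and $V$ is decaying, the essential spectrum of $\PF_-+V$ is the set of Landau levels \cite{Iw}.

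\subsection{Traces and densities}
All Hilbert spaces are separable, and $\|\cdot\|_p$ is the Schatten norm. For a self-adjoint operator $Z$ we denote by $Z[u]$ its quadratic form and by $N(\mu_1,\mu_2;Z)$ the dimension of its spectral subspace for the open interval $(\mu_1,\mu_2)$.

Let $f$ be a convex non-decreasing function vanishing near $-\infty$, and let $Z$ be bounded above. Put
\[
\Sigma_n(f;Z)=\sup\sum_jf(Z[u_j]),
\]
the supremum being taken over orthonormal systems of at most $n$ vectors in the form domain. Jensen's inequality gives $f(Z[u_j])\le(f(Z)u_j,u_j)$. So, if $f(Z)$ is compact, the Ky Fan principle shows that the supremum is attained on a system, possibly empty, of eigenvectors of $Z$ whose eigenvalues $\mu_j$ satisfy $f(\mu_j)>0$. In all cases
\begin{equation}\label{2:trace}
\Tr f(Z)=\sup_n\Sigma_n(f;Z),
\end{equation}
both sides being infinite when $f(Z)$ is not compact. On bounded sets of operators, $\Sigma_n(f;Z)$ is a Lipschitz function of $Z$ in the operator norm.

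By $\Kc$ we denote the class of functions
\begin{equation}\label{2:class}
f(r)=\int_{[0,\infty)}(r-s)_+^3\,dm(s),
\end{equation}
where $m$ is a non-negative locally finite measure. It contains $(r-s)_+^\gamma$ for all $s\ge0$ and $\gamma\ge3$.

The \emph{density} of a closed subspace $\Lc$ of $L_2(X)$, where $X$ is a $\sigma$-finite measure space, is the function $\rho=\sum|\phi_k|^2$, where $\{\phi_k\}$ is an orthonormal basis of $\Lc$. If $P$ is the projection onto $\Lc$ and $w$ is a bounded function, then
\begin{equation}\label{2:HS}
\|wP\|_2^2=\int_X|w|^2\rho\,dx .
\end{equation}
The density of $\Ran P_q$ is $\Bn/2\pi$.

\section{Trace inequalities for a pair of operators}

In this section $W$ and $T$ are arbitrary bounded self-adjoint operators in a Hilbert space, and $E(t)$ is the spectral projection of $T$ for $(-\infty,t]$. Using the functional calculus, we cut both operators at the level $t$:
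\[
W_t=\max(W,t),\qquad T_t=\max(T,t),\qquad Z_t=W_t-T_t .
\]
The families $W_t$, $T_t$ are non-decreasing and Lipschitz in norm. By the spectral theorem, $T_t$ has the strong right derivative $E(t)$, and
\begin{equation}\label{3:key}
E(t)T_t=T_tE(t)=tE(t).
\end{equation}
We first dispose of a compactness question, which does not arise for matrices.

\begin{lemma}\label{3:comp}
If $(W-t)_+E(t)$ is compact for almost all $t$, then $(Z_t)_+$ is compact for all $t$.
\end{lemma}

\begin{proof}
Let $G(t)$ be the spectral projection of $W$ for $(t,\infty)$. For $t'<t''$ choose $\tau\in(t',t'')$ such that $(W-\tau)_+E(\tau)$ is compact. Multiplying this operator by a bounded function of $W$ on the left and by $E(t')$ on the right, we see that $G(t'')E(t')$ is compact. Hence $G(t'')$ differs from $(I-E(t'))G(t'')(I-E(t'))$ by a compact operator, and so
\[
G(t'')\le I-E(t')+\text{compact}.
\]
For every $\ve>0$ we have, with finite sums,
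\[
(W-t)_+\le2\ve+\ve\sum_{k\ge1}G(t+k\ve+\ve),\qquad (T-t)_+\ge\ve\sum_{k\ge1}\big(I-E(t+k\ve)\big).
\]
Thus $Z_t=(W-t)_+-(T-t)_+\le2\ve+\text{compact}$. Since $\ve$ is arbitrary, $Z_t$ has no positive essential spectrum.
\end{proof}

\begin{theorem}\label{3:add}
For any bounded self-adjoint operators $W$ and $T$,
\begin{equation}\label{3:add.1}
\Tr(W-T)_+^3\le3\int_\R\|(W-t)_+E(t)\|_2^2\,dt .
\end{equation}
\end{theorem}

\begin{proof}
We may suppose that the integral is finite, so that Lemma \ref{3:comp} applies. Fix $n$ and put $\varphi(t)=\Sigma_n(r_+^3;Z_t)$. This is a Lipschitz function. It equals $\Sigma_n(r_+^3;W-T)$ for large negative $t$ and vanishes for large positive $t$.

Let $\varphi$ be differentiable at $t$. Take orthonormal eigenvectors $u_j$ of $Z_t$, with eigenvalues $\mu_j>0$, such that $\varphi(t)=\sum\mu_j^3$. We use them as trial vectors for $Z_{t+\eta}$, $\eta>0$. Since $W_{t+\eta}\ge W_t$,
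\[
Z_{t+\eta}[u_j]\ge\mu_j-(T_{t+\eta}-T_t)[u_j]=\mu_j-\eta\|E(t)u_j\|^2+o(\eta).
\]
It follows that
\[
-\varphi'(t)\le3\sum_j\mu_j^2\|E(t)u_j\|^2=3\sum_j\|E(t)Z_tu_j\|^2\le3\|E(t)Z_t\|_2^2 .
\]
By \eqref{3:key}, $E(t)Z_t=E(t)(W_t-t)=E(t)(W-t)_+$. We integrate in $t$, let $n\to\infty$ and use \eqref{2:trace}.
\end{proof}

For matrices the theorem can be stated as a mean value formula.

\begin{corollary}\label{3:matrix}
Let $A=\sum aP_a$ and $C=\sum cQ_c$ be the spectral decompositions of two Hermitian matrices, and let $J$ be the smallest interval containing all the sums $a+c$. For every real $f\in C^4(\R)$ there is $\theta\in J$ such that
\begin{equation}\label{3:mean}
\sum_{a,c}f(a+c)\Tr P_aQ_c-\Tr f(A+C)=\frac{f^{(4)}(\theta)}{24}\,\|AC-CA\|_2^2 .
\end{equation}
In particular, the left-hand side is non-negative for all pairs $A,C$ if and only if $f^{(4)}\ge0$.
\end{corollary}

\begin{proof}
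Denote the left-hand side by $D(f)$; it depends only on the values of $f$ on $J$. Theorem \ref{3:add} with $W=A-s$, $T=-C$ shows that $g(s)=D((\cdot-s)_+^3)\ge0$. By the cyclicity of the trace, $D$ vanishes on polynomials of degree at most three. So Taylor's formula gives $D(f)=\frac16\int_Jf^{(4)}g\,ds$. For $f(r)=r^4$ we find
\[
4\int_Jg\,ds=2\Tr(A^2C^2-ACAC)=\|AC-CA\|_2^2,
\]
and \eqref{3:mean} follows from the mean value theorem. To see that $f^{(4)}\ge0$ is necessary, take non-commuting matrices for which $J$ lies in a small neighborhood of a given point.
\end{proof}

The same path can be used for the quotient of two operators. For $r\ge1$ we put
\[
F(r)=r-r^{-1}-2\log r,\qquad h(r)=rF'(r)=r+r^{-1}-2,
\]
and we set $F(r)=h(r)=0$ for $r<1$. The function $F$ is convex and non-decreasing.

\begin{theorem}\label{3:mult}
Let $W$ and $T$ be bounded, positive and boundedly invertible. Then
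\begin{equation}\label{3:mult.1}
\Tr F(T^{-1/2}WT^{-1/2})\le\int_0^\infty\|h(W/t)^{1/2}E(t)\|_2^2\,\frac{dt}t .
\end{equation}
\end{theorem}

\begin{proof}
Suppose that the integral is finite. Since $h(W/t)^{1/2}=(tW)^{-1/2}(W-t)_+$, Lemma \ref{3:comp} applies. The family $K_t=T_t^{-1/2}W_tT_t^{-1/2}$, $t>0$, is Lipschitz in norm. It equals $T^{-1/2}WT^{-1/2}$ for small $t$ and $I$ for large $t$. The operator $F(K_t)$ is compact, because $K_t-I\le T_t^{-1/2}(Z_t)_+T_t^{-1/2}$.

Let $\varphi(t)=\Sigma_n(F;K_t)$ be differentiable at $t$, and take orthonormal eigenvectors $u_j$ of $K_t$, with eigenvalues $\mu_j>1$, such that $\varphi(t)=\sum F(\mu_j)$. As $\eta\to+0$,
\[
T_{t+\eta}^{-1/2}u_j=T_t^{-1/2}\Big(u_j-\frac\eta{2t}E(t)u_j\Big)+o(\eta).
\]
Together with $W_{t+\eta}\ge W_t$, this gives
\[
K_{t+\eta}[u_j]\ge\mu_j-\frac\eta t\,\mu_j\|E(t)u_j\|^2+o(\eta).
\]
The operator $R=K_t+K_t^{-1}-2I$ is non-negative, and $Ru_j=h(\mu_j)u_j$. Therefore
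\[
-t\varphi'(t)\le\sum_jh(\mu_j)\|E(t)u_j\|^2=\sum_j\|E(t)R^{1/2}u_j\|^2\le\Tr E(t)RE(t).
\]
By \eqref{3:key},
\[
E(t)RE(t)=E(t)\big(t^{-1}W_t+tW_t^{-1}-2I\big)E(t)=E(t)h(W/t)E(t).
\]
It remains to integrate and let $n\to\infty$.
\end{proof}

For $p>1$ the function $r^p$ is a positive multiple of $\int_0^\infty F(r/s)s^{p-1}ds$. So for matrices \eqref{3:mult.1} contains the inequality $\Tr(A^{1/2}CA^{1/2})^p\le\Tr A^pC^p$ of Lieb and Thirring \cite{LT}.

\section{Estimates for a general kinetic energy}

Now let $T$ be a self-adjoint operator, bounded below, in a closed subspace $\Gc$ of $L_2(X)$. We regard its spectral projections $E(t)$ as projections in $L_2(X)$ and denote the density of $\Ran E(t)$ by $\rho(x,t)$. Being monotone in $t$, this function can be chosen jointly measurable.

\begin{proposition}\label{4:local}
Let $W$ be a real measurable function and $f\in\Kc$. For every finite orthonormal system $\{u_j\}$ in the form domain of $T$ such that $\int|W||u_j|^2dx<\infty$,
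\begin{equation}\label{4:local.1}
\sum_jf\Big(\int_XW|u_j|^2dx-T[u_j]\Big)\le\int_X\int_\R f'(W(x)-t)\,\rho(x,t)\,dt\,dx .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{2:class} and Tonelli's theorem it suffices to take $f(r)=r_+^3$, with $W-s$ in place of $W$. Let $t_0$ be the bottom of the spectrum of $T$. If we replace $W$ by $\max(W,t_0)$, the right-hand side does not change and the left-hand side does not decrease. If we then replace $W$ by $\min(W,M)$, the right-hand side does not increase, while the left-hand side converges to its former value as $M\to\infty$. So we may assume that $t_0\le W\le M$.

Define the bounded operator $\widetilde T$ as $\min(T,M)$ on $\Gc$ and as $M$ on $\Gc^\perp$. Then $\widetilde T[u_j]\le T[u_j]$. For $t<M$ the spectral projection of $\widetilde T$ is $E(t)$, and for $t\ge M$ we have $(W-t)_+=0$. Now \eqref{4:local.1} follows from \eqref{2:trace}, Theorem \ref{3:add} for the pair $W,\widetilde T$, and \eqref{2:HS}.
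\end{proof}

\begin{theorem}\label{4:LT}
Let $\omega\ge0$ be a measurable function on $\R^d$. Let $V$ be real, with $|V|$ form-bounded with respect to $\omega(-i\nabla)$ with bound less than one. Then \eqref{1:general} holds for every $\gamma\ge3$.
\end{theorem}

\begin{proof}
For $T=\omega(-i\nabla)$ we have $\rho(x,t)=(2\pi)^{-d}\meas\{\xi:\omega(\xi)\le t\}$. With $W=-V$ the inner integral in \eqref{4:local.1} equals $(2\pi)^{-d}\int f(-V(x)-\omega(\xi))\,d\xi$. Take $f(r)=r_+^\gamma$ and use \eqref{2:trace}.
\end{proof}

For $\omega=|\xi|^{2l}$, $l>0$, the Weyl asymptotics at large coupling shows that the constant in \eqref{1:general} is the best possible.

Next we count eigenvalues. The hypothesis below is of the kind used in \cite{Ru,Fr1}, and it is the constant that is new.

\begin{theorem}\label{4:CLR}
Let $T\ge0$ act in $L_2(X)$, and let $\rho(x,t)\le K t^\kappa$ for all $t>0$, where $\kappa>1$. Let $W\ge0$, and suppose that $T[u]<\int W|u|^2dx$ for all non-zero $u$ in an $n$-dimensional subspace $\Lc$ of the form domain of $T$. Then
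\begin{equation}\label{4:CLR.1}
n\le C_\kappa K\int_XW^\kappa dx,\qquad C_\kappa=\frac1{\kappa(\kappa^2-1)}\min_{y>0}\frac{e^{\kappa y}}{\sinh y-y}.
\end{equation}
\end{theorem}

\begin{proof}
The unit sphere of $\Lc$ is compact, so for some $M>1$ we have on $\Lc$
\[
T[u]+M^{-1}\|u\|^2\le\int\min(W,M)|u|^2dx .
\]
For $c=e^y>1$ put
\[
\widetilde W=\max(c\min(W,M),M^{-1}),\qquad\widetilde T=\min(\max(T,M^{-1}),cM).
\]
Then $\widetilde W[u]\ge c\,\widetilde T[u]$ on $\Lc$. Hence the quadratic form of $\widetilde T^{-1/2}\widetilde W\widetilde T^{-1/2}$ is at least $c$ on the unit vectors of $\widetilde T^{1/2}\Lc$. We apply Theorem \ref{3:mult} to $\widetilde W,\widetilde T$. Only $t\in[M^{-1},cM)$ contribute to the integral. For these $t$ the spectral projection of $\widetilde T$ is $E(t)$, and $h(\widetilde W/t)\le h(cW/t)$. So
\[
nF(c)\le K\int_X\int_0^\infty h(cW/t)\,t^{\kappa-1}dt\,dx=\frac{2Kc^\kappa}{\kappa(\kappa^2-1)}\int_XW^\kappa dx .
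\]
Since $F(c)=2(\sinh y-y)$, this is \eqref{4:CLR.1}.
\end{proof}

For $-\Delta$ in $\R^d$ we have $\kappa=d/2$, and $K$ is the quasi-classical constant. The choices $y=2.36$, $1.63$, $1.26$ give
\[
C_{3/2}<6.37,\qquad C_2<5.27,\qquad C_{5/2}<4.93 .
\]
The choice $y=3/\kappa$ gives $C_\kappa\le\frac{2e^3}9\frac{\kappa^2}{\kappa^2-1}$, which is less than $5.03$ for $d\ge6$. The best earlier values known to us are about $6.87$ for $d=3$ and $6.03$ for $d=4$ \cite{Li}, and they exceed $5.3$ for $d\ge5$ \cite{HKRV,CR}.

\section{Toeplitz-type operators and the gaps}

We return to the Landau Hamiltonian. To reach the gap $(\Lambda_q,\Lambda_{q+1})$, we compress the operator to the Landau subspaces on either side of it. Put $\Pi_q=P_0+\dots+P_q$ and $\Pi_{-1}=0$. Let $L_q'$ and $L_q''$ be the compressions of $\Pn+V$ to $\Ran\Pi_q$ and to its orthogonal complement. They are self-adjoint by the Kato--Rellich theorem, and $L''_{-1}=\Pn+V$.

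\begin{proposition}\label{5:Toeplitz}
For every potential $V$ and every $f\in\Kc$,
\begin{align}
\Tr f(L_q'-\Lambda_q)&\le\frac{\Bn}{2\pi}\sum_{j=0}^q\int f(V-\Lambda_j)\,dx,&&q\ge0,\label{5:up}\\
\Tr f(\Lambda_{q+1}-L_q'')&\le\frac{\Bn}{2\pi}\sum_{j=0}^\infty\int f(-V-\Lambda_j)\,dx,&&q\ge-1.\label{5:down}
\end{align}
\end{proposition}

\begin{proof}
For \eqref{5:up} we use \eqref{2:trace} and Proposition \ref{4:local} with $\Gc=\Ran\Pi_q$, $T=\Lambda_q-\Pn$ and $W=V$. Here
\[
\rho(x,t)=\frac{\Bn}{2\pi}\,\#\{j:0\le j\le q,\ \Lambda_j\le t\}.
\]
For \eqref{5:down} we take the complementary subspace, $T=\Pn-\Lambda_{q+1}$ and $W=-V$. The density is then given by the same formula without the restriction $j\le q$.
\end{proof}

The off-diagonal blocks cannot add eigenvalues to a gap. This is a familiar property of block operators, and we include the proof in the form we need.

\begin{lemma}\label{5:gap}
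Let $L$ be self-adjoint, and let $\Pi$ be an orthogonal projection preserving the domain of $L$. Suppose that the compressions $L'$, $L''$ of $L$ to $\Ran\Pi$ and $\Ran(I-\Pi)$ are self-adjoint. Then for real $\mu_1<\mu_2$,
\[
N(\mu_1,\mu_2;L)\le N(\mu_1,\infty;L')+N(-\infty,\mu_2;L'').
\]
\end{lemma}

\begin{proof}
Otherwise the spectral subspace on the left contains a vector $u\ne0$ orthogonal to both spectral subspaces on the right. Write $u'=\Pi u$ and $u''=u-u'$. Then $L'[u']\le\mu_1\|u'\|^2$ and $L''[u'']\ge\mu_2\|u''\|^2$. With $\mu=(\mu_1+\mu_2)/2$ and $r=(\mu_2-\mu_1)/2$ we get
\[
\operatorname{Re}\big((L-\mu)u,u''-u'\big)=(L''-\mu)[u'']-(L'-\mu)[u']\ge r\|u\|^2 .
\]
Since $\|u''-u'\|=\|u\|$, this contradicts $\|(L-\mu)u\|<r\|u\|$.
\end{proof}

\section{Eigenvalues near the Landau levels}

We can now prove the main result on the Landau Hamiltonian. Eigenvalues are always counted with multiplicity.

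\begin{theorem}\label{6:main}
Let $V$ be a decaying potential and $f\in\Kc$; for example, $f(r)=(r-s)_+^\gamma$ with $s\ge0$ and $\gamma\ge3$.
\begin{enumerate}
\item Suppose that $v_1\le V\le v_2$, where $v_1\le0\le v_2$ and $v_2-v_1<2\Bn$. Let $\lambda_{q,k}$ be the eigenvalues of $\Pn+V$ in $[\Lambda_q+v_1,\Lambda_q+v_2]$. Then for every $q\ge0$ and either sign,
\begin{equation}\label{6:cluster}
\sum_kf\big(\pm(\lambda_{q,k}-\Lambda_q)\big)\le\frac{\Bn}{2\pi}\int f(\pm V)\,dx .
\end{equation}
\item For $V$ of any size, the eigenvalues $\lambda$ of $\Pn+V$ satisfy
\begin{equation}\label{6:bottom}
\sum_{\lambda<0}f(-\lambda)\le\frac{\Bn}{2\pi}\sum_{j=0}^\infty\int f(-V-\Lambda_j)\,dx
\end{equation}
and, for every $q\ge0$,
\begin{multline}\label{6:gap}
\sum_{\Lambda_q<\lambda<\Lambda_{q+1}}f\big(\min(\lambda-\Lambda_q,\Lambda_{q+1}-\lambda)\big)\\
\le\frac{\Bn}{2\pi}\int\Big(\sum_{j=0}^qf(V-\Lambda_j)+\sum_{j=0}^\infty f(-V-\Lambda_j)\Big)dx .
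\end{multline}
\end{enumerate}
\end{theorem}

\begin{proof}
The estimate \eqref{6:bottom} is \eqref{5:down} with $q=-1$. For $0<r<\Bn$, Lemma \ref{5:gap} gives
\begin{multline*}
N(\Lambda_q+r,\Lambda_{q+1}-r;\Pn+V)\\
\le N(\Lambda_q+r,\infty;L_q')+N(-\infty,\Lambda_{q+1}-r;L_q'').
\end{multline*}
We multiply by $f'(r)$, integrate in $r$ and apply Proposition \ref{5:Toeplitz}. This proves \eqref{6:gap}.

Under the hypothesis of the first part, $L_q''\ge\Lambda_{q+1}+v_1>\Lambda_q+v_2$. We use Lemma \ref{5:gap} with $\mu_2=\Lambda_{q+1}+v_1$ and obtain
\[
\#\{k:\lambda_{q,k}>\Lambda_q+r\}\le N(\Lambda_q+r,\infty;L_q'),\qquad r>0 .
\]
Hence the sum in \eqref{6:cluster} with the sign $+$ is at most $\Tr f(L_q'-\Lambda_q)$. Since $V<\Lambda_1$, only the term $j=0$ is present in \eqref{5:up}. Similarly, for $q\ge1$ we have $L_{q-1}'\le\Lambda_{q-1}+v_2<\Lambda_q+v_1$, so the sum with the sign $-$ is at most $\Tr f(\Lambda_q-L_{q-1}'')$. For $q=0$ this last bound is trivial. In \eqref{5:down}, again, only the term $j=0$ is present.
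\end{proof}

Neither the constant nor the exponent can be improved. In the statements below, $r_-^0$ means the indicator function of the set $r<0$.

\begin{theorem}\label{6:sharp}
\begin{enumerate}
\item Let $f(r)=r_+^\gamma$, $\gamma\ge3$. For no $q$ and for neither sign can the constant $\Bn/2\pi$ in \eqref{6:cluster} be reduced.
\item For every $\gamma\in[0,3)$ there is a continuous compactly supported $V$ with $-2\Bn<V\le0$ such that
\begin{equation}\label{6:fail}
\Tr(\Pn+V)_-^\gamma>\frac{\Bn}{2\pi}\int V_-^\gamma dx=\frac{\Bn}{2\pi}\sum_{q=0}^\infty\int(\Lambda_q+V)_-^\gamma dx .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $\chi$ be the indicator function of a square with side $R$, and let $V=\pm\ve\chi$. Denote by $P_q^V$ the spectral projection of the cluster. Expanding the resolvent in the Riesz integral, we see that $\pm\ve^{-1}(\Pn+V-\Lambda_q)P_q^V$ converges in norm to $Y=P_q\chi P_q$ as $\ve\to0$. So any admissible constant is at least $R^{-2}\Tr Y^\gamma$. We have $0\le Y\le I$ and
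\[
\Tr Y=\frac{\Bn R^2}{2\pi},\qquad\Tr(Y-Y^2)=\|\chi P_q(1-\chi)\|_2^2=O(R).
\]
Since $Y^\gamma\ge Y-(\gamma-1)(Y-Y^2)$, the claim follows as $R\to\infty$.

(2) Let first $1\le\gamma<3$. We start with the periodic function
\[
U(x_1)=\sigma+\ve\cos\xi x_1,\qquad(\gamma-1)\Bn<\sigma<2\Bn,
\]
where $\xi>0$ and $\ve$ is so small that $0<U<2\Bn$. In the gauge $\mathbf A=(0,\Bn x_1)$, the Fourier transform in $x_2$ decomposes $\Pn-U$ into the operators
\[
-\partial_1^2+(\Bn x_1-k)^2-\Bn-U(x_1),\qquad k\in\R .
\]
Let $-e(k)<0$ be the lowest eigenvalue and $\phi(x_1,k)$ the positive normalized eigenfunction. After the shift $y=x_1-k/\Bn$ we have a harmonic oscillator, with real eigenfunctions $\psi_n$ and level spacing $2\Bn$, perturbed by $-\ve\cos(\xi y+\theta)$, where $\theta=\xi k/\Bn$. The matrix elements $m_n=(e^{i\xi y}\psi_0,\psi_n)$ satisfy
\[
m_0=e^{-\tau/2},\qquad|m_n|^2=e^{-\tau}\frac{\tau^n}{n!},\qquad\tau=\frac{\xi^2}{2\Bn}.
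\]
Regular perturbation theory gives, uniformly in $k$,
\[
e(k)=\sigma+\ve e^{-\tau/2}\cos\theta+\ve^2\sum_{n\ge1}\frac{\big(\operatorname{Re}(e^{i\theta}m_n)\big)^2}{2n\Bn}+O(\ve^3).
\]
Denoting by $\langle\cdot\rangle$ the mean over a period, we obtain
\begin{multline*}
\langle e^\gamma\rangle-\langle U^\gamma\rangle\\
=\frac{\gamma\sigma^{\gamma-2}\ve^2}4\Big[\frac\sigma{\Bn}e^{-\tau}\sum_{n\ge1}\frac{\tau^n}{n\,n!}-(\gamma-1)(1-e^{-\tau})\Big]+O(\ve^3).
\end{multline*}
The bracket equals $(\sigma/\Bn-\gamma+1)\tau+O(\tau^2)$. We fix a small $\xi$, and then a small $\ve$, so that
\begin{equation}\label{6:means}
\langle e^\gamma\rangle>\langle U^\gamma\rangle .
\end{equation}

Next we cut $U$ off. Let $\ell=2\pi/\xi$, take a positive integer $M$, and put $\delta=\Bn\ell/M$. The functions
\[
u_{j,n}(x)=(2\pi\delta)^{-1/2}\int_{j\delta}^{(j+1)\delta}e^{ik(x_2-2\pi n/\delta)}\phi(x_1,k)\,dk,\qquad j,n\in\mathbb Z,
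\]
are orthonormal. They satisfy $(\Pn-U)[u_{j,n}]=-e_j$, where $e_j$ is the mean of $e$ over the interval of integration. The moduli $|u_{j+M,n}|$ and $|u_{j,n+1}|$ are the translates of $|u_{j,n}|$ by $(\ell,0)$ and $(0,2\pi/\delta)$. Thus $M$ of these functions are attached to each cell of a lattice whose cells have area $2\pi M/\Bn$.

Let $V_R=-\chi_RU$, where $\chi_R$ is continuous, takes values in $[0,1]$, equals $1$ on a square with side $R$, and vanishes outside the concentric square with side $R+1$. Then
\[
(\Pn+V_R)[u_{j,n}]=-e_j+\int(1-\chi_R)U|u_{j,n}|^2dx .
\]
The last integral is smaller than any given number for all cells in the square whose distance from its boundary exceeds a constant independent of $R$. By \eqref{2:trace},
\[
\liminf_{R\to\infty}R^{-2}\Tr(\Pn+V_R)_-^\gamma\ge\frac{\Bn}{2\pi M}\sum_{j=0}^{M-1}e_j^\gamma .
\]
The right-hand side tends to $\frac{\Bn}{2\pi}\langle e^\gamma\rangle$ as $M\to\infty$. On the other hand, $R^{-2}\int|V_R|^\gamma dx\to\langle U^\gamma\rangle$. So \eqref{6:means} gives \eqref{6:fail} for $V=V_R$ with large $R$.

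Finally, let $0\le\gamma<1$, and suppose that the inequality opposite to \eqref{6:fail} holds for all $V$ in the stated class. As in \cite{AL}, we apply it to $-(V+s)_-\le V+s$ and integrate over $s>0$. We get the same inequality with the exponent $\gamma+1$, which has just been disproved.
\end{proof}

In dimension three the operator with a constant field is $\Pn-\partial_3^2$. We put $c_\gamma=(2\pi)^{-1}\int_{-1}^1(1-\xi^2)^\gamma d\xi$.

\begin{theorem}\label{6:3d}
Let $\gamma\ge0$. The inequality
\begin{equation}\label{6:3d.1}
\Tr(\Pn-\partial_3^2+V)_-^\gamma\le c_\gamma\frac{\Bn}{2\pi}\sum_{q=0}^\infty\int_{\R^3}(\Lambda_q+V)_-^{\gamma+1/2}dx
\end{equation}
holds for all bounded real $V$ on $\R^3$ if and only if $\gamma\ge5/2$.
\end{theorem}

\begin{proof}
We use the following theorem of Laptev and Weidl \cite{LW}. If $\gamma\ge3/2$ and $\mathcal W(x_3)$ is a measurable family of non-negative compact operators with $\Tr\mathcal W^{\gamma+1/2}$ integrable, then
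\[
\Tr(-\partial_3^2-\mathcal W)_-^\gamma\le c_\gamma\int_\R\Tr\mathcal W(x_3)^{\gamma+1/2}dx_3 .
\]
Take $\mathcal W(x_3)=(\Pn+V(\cdot,x_3))_-$, so that $\Pn-\partial_3^2+V\ge-\partial_3^2-\mathcal W$. For $\gamma+1/2\ge3$ the trace under the integral is bounded by \eqref{5:down} with $q=-1$, and \eqref{6:3d.1} follows.

For $\gamma<5/2$, let $V_0(x_1,x_2)$ satisfy \eqref{6:fail} with the exponent $\gamma+1/2$, and let $\lambda_k$ be the negative eigenvalues of $\Pn+V_0$. Put $V=V_0$ for $0<x_3<R$ and $V=0$ elsewhere. Restricting the form to functions supported in this layer, we bound the left-hand side of \eqref{6:3d.1} below by
\[
\sum_k\sum_{n\ge1}(\lambda_k+\pi^2n^2R^{-2})_-^\gamma .
\]
After division by $R$, the lower limit of this sum as $R\to\infty$ is at least $c_\gamma\sum_k|\lambda_k|^{\gamma+1/2}$. So \eqref{6:3d.1} fails for large $R$.
\end{proof}

We conclude with the perturbed field $B=\Bn+b$, where $b$ is smooth and tends to zero at infinity. No rate of decay and no bounds on the derivatives are required. Let $\Hc_j$ be the spectral subspace of $\PF_-$ for the interval $I_j=(\Lambda_j-\Bn,\Lambda_j+\Bn)$, and let $\rho_j$ be its density. The functions $\rho_j$ are bounded, since $e^{-\PF_-}$ maps $L_2$ to $L_\infty$ by the diamagnetic inequality. For $b=0$ they equal $\Bn/2\pi$. For a fixed $\gamma$ we put
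\[
S_q^\pm(V)=\Big(\sum_{\lambda\in I_q}(\lambda-\Lambda_q)_\pm^\gamma\Big)^{1/\gamma},
\]
where $\lambda$ runs over the eigenvalues of $\PF_-+V$. The next estimate is a counterpart of the effective potential $V+2qb$ of \cite{RT2}.

\begin{theorem}\label{6:magn}
Let $\gamma\ge3$, let $V$ be decaying, and suppose that $2(q+1)\sup|b|+\sup|V|<\Bn$. Then
\begin{equation}\label{6:magn.1}
S_q^\pm(V)\le\Big(\int V_\pm^\gamma\rho_q\,dx\Big)^{1/\gamma}+2\sum_{j=0}^{q-1}\Big(\int b_\pm^\gamma\rho_j\,dx\Big)^{1/\gamma}.
\end{equation}
Moreover, $\rho_0\le(2\pi)^{-1}\sup B$.
\end{theorem}

\begin{proof}
Put $\beta=\sup|b|$. By \eqref{2:comm}, the non-zero spectra of $\PF_-$ and of $\PF_-+2\Bn+2b$ coincide, with multiplicities. So for every non-zero point $\lambda$ of the spectrum of $\PF_-$ there is another point of this spectrum within $2\beta$ of $\lambda-2\Bn$. Repeating this step, we must arrive at $0$. Hence the spectrum of $\PF_-$ lies in the union of the intervals $[\Lambda_j-2j\beta,\Lambda_j+2j\beta]$, $j\ge0$. We also see that
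\begin{equation}\label{6:susy}
S_0^\pm(0)=0,\qquad S_j^\pm(0)=S_{j-1}^\pm(2b),\quad j\ge1 .
\end{equation}

Let $\Gc=\Hc_0\oplus\dots\oplus\Hc_q$, and let $L'$, $L''$ be the compressions of $\PF_-+V$ to $\Gc$ and $\Gc^\perp$. Our hypothesis gives $L''\ge\Lambda_q+\Bn$, so $S_q^+(V)\le\|(L'-\Lambda_q)_+\|_\gamma$ by Lemma \ref{5:gap}. We write $L'-\Lambda_q=Y_1+Y_2$, where $Y_1$ equals $\PF_--\Lambda_q$ on $\Hc_q$ and vanishes on $\Gc\ominus\Hc_q$. Then $Y_2[u]=\int V|u|^2dx-T[u]$, where $T=0$ on $\Hc_q$ and $T=\Lambda_q-\PF_-\ge\Bn>\sup|V|$ on $\Gc\ominus\Hc_q$. Proposition \ref{4:local} gives $\Tr(Y_2)_+^\gamma\le\int V_+^\gamma\rho_q\,dx$. Since $Y_1+Y_2\le(Y_1)_++(Y_2)_+$, the min-max principle and the triangle inequality yield, for the upper sign,
\begin{equation}\label{6:step}
S_q^\pm(V)\le S_q^\pm(0)+\Big(\int V_\pm^\gamma\rho_q\,dx\Big)^{1/\gamma}.
\end{equation}
For the lower sign we note that the compression of $\PF_-+V$ to $\Hc_0\oplus\dots\oplus\Hc_{q-1}$ is at most $\Lambda_q-\Bn$. On the orthogonal complement of this subspace we repeat the argument with $W=-V$, with $T=0$ on $\Hc_q$, and with $T=\PF_--\Lambda_q\ge\Bn$ on the rest.

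The hypothesis of the theorem also holds for the potential $2b$ and every index $j<q$. So \eqref{6:magn.1} follows by applying \eqref{6:step} and \eqref{6:susy} in turn.

Finally, a function $u\in\Hc_0$ is $e^{-\Psi}$ times an entire function. With $B_1=\sup B$, the function $|u(y)|^2e^{B_1|y-x|^2/2}$ has a subharmonic logarithm in $y$, and hence is subharmonic. The mean of $|u|^2$ over the circle $|y-x|=r$ is therefore at least $|u(x)|^2e^{-B_1r^2/2}$. Integration in $r$ gives $|u(x)|^2\le(2\pi)^{-1}B_1\|u\|^2$, which is the stated bound for $\rho_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} M. Aizenman, E. H. Lieb, On semi-classical bounds for eigenvalues of Schr\"odinger operators, Phys. Lett. A \textbf{66} (1978), 427--429.

\bibitem{AHS} J. Avron, I. Herbst, B. Simon, Schr\"odinger operators with magnetic fields. I, Duke Math. J. \textbf{45} (1978), 847--883.

\bibitem{Be} F. A. Berezin, Covariant and contravariant symbols of operators, Math. USSR Izv. \textbf{6} (1972), 1117--1151.

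\bibitem{CR} T. Carvalho Corso, T. Ried, On a variational problem related to the Cwikel--Lieb--Rozenblum and Lieb--Thirring inequalities, Comm. Math. Phys. \textbf{406} (2025).

\bibitem{ELV} L. Erd\H os, M. Loss, V. Vougalter, Diamagnetic behavior of sums of Dirichlet eigenvalues, Ann. Inst. Fourier \textbf{50} (2000), 891--907.

\bibitem{Fr1} R. L. Frank, Cwikel's theorem and the CLR inequality, J. Spectr. Theory \textbf{4} (2014), 1--21.

\bibitem{Fr2} R. L. Frank, The Lieb--Thirring inequalities: recent results and open problems, Proc. Sympos. Pure Math. \textbf{104} (2021), 45--86.

\bibitem{FLW} R. L. Frank, M. Loss, T. Weidl, P\'olya's conjecture in the presence of a constant magnetic field, J. Eur. Math. Soc. \textbf{11} (2009), 1365--1383.

\bibitem{FO} R. L. Frank, R. Olofsson, Eigenvalue bounds for Schr\"odinger operators with a homogeneous magnetic field, Lett. Math. Phys. \textbf{97} (2011), 227--241.

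\bibitem{Go} S. Golden, Lower bounds for the Helmholtz function, Phys. Rev. \textbf{137} (1965), B1127--B1128.

\bibitem{He} O. Hein\"avaara, Convolution comparison measures, preprint, 2026.

\bibitem{HKRV} D. Hundertmark, P. Kunstmann, T. Ried, S. Vugalter, Cwikel's bound reloaded, Invent. Math. \textbf{231} (2023), 111--167.

\bibitem{Iv} V. Ivrii, \emph{Microlocal Analysis and Precise Spectral Asymptotics}, Springer, 1998.

\bibitem{Iw} A. Iwatsuka, The essential spectrum of two-dimensional Schr\"odinger operators with perturbed constant magnetic fields, J. Math. Kyoto Univ. \textbf{23} (1983), 475--480.

\bibitem{LW} A. Laptev, T. Weidl, Sharp Lieb--Thirring inequalities in high dimensions, Acta Math. \textbf{184} (2000), 87--111.

\bibitem{Li} E. H. Lieb, Bounds on the eigenvalues of the Laplace and Schr\"odinger operators, Bull. Amer. Math. Soc. \textbf{82} (1976), 751--753.

\bibitem{LSY1} E. H. Lieb, J. P. Solovej, J. Yngvason, Asymptotics of heavy atoms in high magnetic fields. II, Comm. Math. Phys. \textbf{161} (1994), 77--124.

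\bibitem{LSY2} E. H. Lieb, J. P. Solovej, J. Yngvason, Ground states of large quantum dots in magnetic fields, Phys. Rev. B \textbf{51} (1995), 10646--10665.

\bibitem{LT} E. H. Lieb, W. E. Thirring, Inequalities for the moments of the eigenvalues of the Schr\"odinger Hamiltonian and their relation to Sobolev inequalities, in: \emph{Studies in Mathematical Physics}, Princeton Univ. Press, 1976, 269--303.

\bibitem{Ra} G. D. Raikov, Eigenvalue asymptotics for the Schr\"odinger operator with homogeneous magnetic potential and decreasing electric potential. I, Comm. Partial Differential Equations \textbf{15} (1990), 407--434.

\bibitem{RW} G. D. Raikov, S. Warzel, Quasi-classical versus non-classical spectral asymptotics for magnetic Schr\"odinger operators with decreasing electric potentials, Rev. Math. Phys. \textbf{14} (2002), 1051--1072.

\bibitem{RT1} G. Rozenblum, G. Tashchiyan, On the spectral properties of the perturbed Landau Hamiltonian, Comm. Partial Differential Equations \textbf{33} (2008), 1048--1081.

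\bibitem{RT2} G. Rozenblum, G. Tashchiyan, On the spectral properties of the Landau Hamiltonian perturbed by a moderately decaying magnetic field, arXiv:0901.3036.

\bibitem{Ru} M. Rumin, Spectral density and Sobolev inequalities for pure and mixed states, Geom. Funct. Anal. \textbf{20} (2010), 817--844.

\bibitem{Th} C. J. Thompson, Inequality with applications in statistical mechanics, J. Math. Phys. \textbf{6} (1965), 1812--1813.

\end{thebibliography}

\end{document}
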